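# The local circular law under minimal moment assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how many moments the local circular law needs for an $N\times N$ matrix with i.i.d. entries. In the bulk, finite variance suffices on every scale $r\gg N^{-1/2}$. At the edge this is false: on the scale $N^{-a}$ the critical number of moments is $2+2a/(1+a)$, which tends to $8/3$ as $a\to1/2$. With four moments, the error $N^{\varepsilon}$ in Yin's theorem can be replaced by $O(\log N)$ at all locations and scales. The proofs compare the characteristic polynomial with its conditional second moment, one row at a time.

## 1. Introduction and main results

Let $X=N^{-1/2}(\xi_{ij})$ be an $N\times N$ matrix, where the $\xi_{ij}$ are independent real or complex variables with mean zero and $\mathbb E|\xi_{ij}|^2=1$. Let $\mu_1,\dots,\mu_N$ be its eigenvalues. The circular law says that they are asymptotically uniform on the unit disk. It goes back to Ginibre [11], Girko [12] and Bai [4]. Tao and Vu [21] proved it for i.i.d. entries with no further assumption.

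The local version concerns a disk $D(z_0,r)$ whose center and radius may depend on $N$. With $\mathrm dA$ denoting Lebesgue measure, put
$$
\mathcal E_N(f)=\sum_j f\Big(\frac{\mu_j-z_0}{r}\Big)-\frac N\pi\int_{|z|<1}f\Big(\frac{z-z_0}{r}\Big)\mathrm dA(z).
$$
We say that *the local law holds at $(z_0,r)$* if $\mathcal E_N(f)/(Nr^2)\to0$ in probability for every continuous compactly supported $f$. This requires $Nr^2\to\infty$.

For smooth $f$, $r=N^{-a}$ with $0<a\le1/2$, and entries with subexponential tails, Yin [23] proved that $|\mathcal E_N(f)|\le N^\varepsilon$ with probability at least $1-N^{-k}$, for all $\varepsilon,k>0$ and every $z_0$. This completed the work of Bourgade, Yau and Yin [7, 8]; see also [22]. Alt, Erdős and Krüger [2, 3] allowed variance profiles. Cipolloni, Erdős and Schröder [10] found the Gaussian fluctuations of $\mathcal E_N(f)$ on mesoscopic scales in the bulk. These results assume moments of all orders.

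Götze, Naumov and Tikhomirov [13] assumed $4+\delta$ moments and obtained the error $\log^5N$ away from the edge. They left open the case $\delta=0$, the power of the logarithm, and the edge. Osman's bulk universality theorem [17] also uses more than four moments. We know of no earlier result that reaches the scales $N^{-1/2+\varepsilon}$ with four moments or fewer.

In the next three statements, the $\xi_{ij}$ are copies of a fixed variable $\xi$ with $\mathbb E\xi=0$ and $\mathbb E|\xi|^2=1$.

**Theorem 1.1 (Bulk).** *Fix $\tau>0$. If $|z_0|\le1-\tau$, $r\to0$ and $Nr^2\to\infty$, then the local law holds at $(z_0,r)$.*

This is the moment assumption of the global law, and the range of scales is optimal. One might hope for the same statement at every $z_0$, but it is false.

**Theorem 1.2 (Edge).** *Let $r\to0$ and $Nr^2/\log^3N\to\infty$.*

*(i) The local law holds at $(z_0,r)$ for every bounded sequence $z_0$ if*
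$$
\mathbb E\min\{|\xi|^2/r,\ |\xi|^4/N\}\to0.\tag{1.1}
$$

*(ii) Let $T=\sqrt{N/r}\,\log N$. Suppose that $\mathbb E|\xi|^2\mathbf 1(|\xi|>T)\ge8r$ along a sequence of values of $N$. Along this sequence there are points $z_0$ with $|z_0|=1$ such that $D(z_0,r)$ contains $o_{\mathbb P}(Nr^2)$ eigenvalues. In particular, the local law fails.*

**Corollary 1.3.** *Let $r=N^{-a}$ with $0<a<1/2$, and let $p(a)=2+2a/(1+a)$. If $\mathbb E|\xi|^{p(a)}<\infty$, the local law holds for every bounded $z_0$. If $\mathbb E|\xi|^p=\infty$ for some $p<p(a)$, it fails at the edge. Hence it holds for all $a<1/2$ and all bounded $z_0$ if and only if $\mathbb E|\xi|^p<\infty$ for every $p<8/3$.*

The last result is quantitative and does not need identical distributions. We write $s_{\min}$ for the least singular value.

**Theorem 1.4.** *Assume that $\mathbb E|\xi_{ij}|^4\le C_0$, $|z_0|\le C_0$ and $N^{-1/2}\le r\le C_0$. Let $f$ be smooth and supported in the unit disk. For $0<\eta\le1/N$ put $q(\eta)=\sup_{|z-z_0|\le r}\mathbb P(s_{\min}(X-z)\le\eta)$. Then for all $\lambda\ge1$,*
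$$
\mathbb P\big(|\mathcal E_N(f)|\ge\lambda\log(1/\eta)\big)\le Ce^{-c\lambda}+CN^4(\eta+q(\eta)),
$$
*where $c,C>0$ depend only on $C_0$ and $f$.*

Tao and Vu [20, Theorem 2.1] proved the following for i.i.d. entries with a fixed law of finite nonzero variance. For every $k$ there is $B$ such that, uniformly for bounded $z$,
$$
\mathbb P(s_{\min}(X-z)\le N^{-B})\le CN^{-k}.\tag{1.2}
$$
So for i.i.d. entries with four moments, Theorem 1.4 gives
$$
\mathbb P(|\mathcal E_N(f)|\ge\lambda\log N)\le Ce^{-c_k\lambda}+C_kN^{-k}.
$$
This answers the three questions from [13] for a single i.i.d. matrix. With the weaker singular value bound used in [7], the choice $\eta=\exp(-N^{\varepsilon/2})$ recovers Yin's theorem.

*Remark.* At the edge we do not reach every scale with $Nr^2\to\infty$. Theorem 1.2 loses a factor $\log^3N$, and Theorem 1.4 loses $\log N$. The conditions in (i) and (ii) determine the critical exponent, but they are not exact complements.

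## 2. Proof of the main theorems

We write $\langle M\rangle=N^{-1}\operatorname{Tr}M$ and $\|M\|_2=\langle MM^*\rangle^{1/2}$. The operator and Hilbert–Schmidt norms are $\|M\|$ and $\|M\|_{\rm HS}$. For a row vector $b$ and $K\ge0$, put $\|b\|_K^2=bKb^*$. The area average over $D$ is $\operatorname{Av}_D$, and $\partial\bar\partial=\Delta/4$. By rescaling and monotone approximation, we may assume that $f$ is smooth and supported in the open unit disk.

### 2.1. Separating the large entries

Conditioning on the large entries is a standard device; see [1] for Wigner matrices. It normally leaves entries of variance zero. The following version keeps the variance exactly constant.

**Lemma 2.1.** *For all large $T$, one can construct $\xi$ together with a label $\omega\in\{0\}\cup\{x:|x|>T\}$ so that $\xi=\sigma(\alpha+\zeta)$. Here $\sigma^2=\operatorname{Var}(\xi\mid|\xi|\le T)$, $\alpha$ is a function of $\omega$, and:*

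1. *$\mathbb E[\zeta\mid\omega]=0$, $\mathbb E[|\zeta|^2\mid\omega]=1$ and $\mathbb E|\zeta|^4<\infty$.*
2. *$\mathbb E\alpha=0$, and $\delta:=\mathbb E|\alpha|^2=\sigma^{-2}-1\to0$ as $T\to\infty$.*
3. *On $\{|x|>T\}$ the law of $\omega$ is at most twice the law of $\xi$, and $\mathbb P(\omega=0)\ge3/4$. Also $|\alpha|\le2(1+|\omega|)$, and $|\zeta|\le4T$ when $\omega=0$.*

*Proof.* Let $\nu$ be the law of $\xi$. Let $\nu_0$ be $\nu$ conditioned on $|x|\le T$, and let $\mu$ be its mean. For $|x|>T$ put
$$
e(x)=\frac{\sigma^2}{|x-\mu|^2}\le\frac12,\qquad \nu_x=(1-e(x))\delta_x+e(x)\nu_0 .
$$
The variance of $\nu_x$ is $e\sigma^2+e(1-e)|x-\mu|^2=\sigma^2$.

Give $\omega$ the law $\nu(\mathrm dx)/(1-e(x))$ on $\{|x|>T\}$, with the remaining mass at $0$, and sample $\xi$ from $\nu_\omega$. The mixture agrees with $\nu$ on $\{|x|>T\}$ and is a multiple of $\nu_0$ elsewhere, so it equals $\nu$.

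Set $\sigma\alpha=\mathbb E[\xi\mid\omega]$. The centered fourth moment of $\nu_x$ is at most $1+16e(x)|x|^4\le C|x|^2$, so $\mathbb E|\zeta|^4<\infty$. The other claims follow directly. $\square$

Apply the lemma independently to each entry, and let $A=(\alpha_{ij})$ and $Y=(\zeta_{ij})$. Then $\hat X:=X/\sigma=(A+Y)/\sqrt N$. By the law of large numbers, the event
$$
\Omega=\{\|A\|_{\rm HS}^2\le2\delta N^2\}
$$
has probability tending to one. In the setting of Theorem 1.4 we simply take $A=0$, $Y=(\xi_{ij})$, $\sigma=1$ and $\delta=0$.

With $H=A/\sqrt N-z$ and $v>0$, define
$$
L(z)=\log|\det(\hat X-z)|^2,\qquad \Phi_v(z)=\max_{t\ge0}\big[\langle\log(HH^*+vt)\rangle-t\big].
$$
Write $\Phi=\Phi_1$, and let $t_*(z)$ be its maximizer. When $A=0$, the function $\Phi_v$ equals
$$
V_v(z)=\begin{cases}\log v+|z|^2/v-1,&|z|^2\le v,\\ \log|z|^2,&|z|^2>v.\end{cases}
$$
With $\hat z_0=z_0/\sigma$ and $\hat r=r/\sigma$, Green's formula gives
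$$
\mathcal E_N(f)=\frac1{4\pi}\int\Delta f(x)\,(L-NV_{1+\delta})(\hat z_0+\hat rx)\,\mathrm dA(x).\tag{2.1}
$$

### 2.2. Reduction to three lemmas

In these lemmas $D=D(z_0,r)$ lies in a fixed bounded set, and $r\ge N^{-1/2}$. Except in Lemma 2.2(c), $T$ is fixed.

**Lemma 2.2.** *(a) In the i.i.d. setting, $\operatorname{Av}_D|L-N\Phi|=O_{\mathbb P}(\log^3N)$.*

*(b) In the setting of Theorem 1.4,*
$$
\mathbb P\big(\operatorname{Av}_D|L-NV_1|\ge\lambda\log(1/\eta)\big)\le Ce^{-c\lambda}+Ce^{-N}+CN^4(\eta+q(\eta)).
$$

*(c) $\mathbb E[e^{L(z)}\mid\text{labels}]\le C\sqrt N\,e^{N\Phi(z)}$, with $C$ absolute.*

**Lemma 2.3.** *Let $D\subset\{|z|\le1-\tau\}$ and $Nr^2\to\infty$, and let $\delta$ be small in terms of $\tau$. Then*
$$
\int\Delta f(x)\,(L-N\Phi)(z_0+rx)\,\mathrm dA(x)=o_{\mathbb P}(Nr^2).
$$

**Lemma 2.4.** *(a) $\Phi$ is continuous, and $0\le\partial\bar\partial\Phi\le1$ in the sense of distributions.*

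*(b) Let $\delta$ be small in terms of $\tau$. On $\Omega$, for $|z|\le1-\tau$, we have $t_*(z)\ge\tau/2$ and $\partial\bar\partial\Phi(z)\ge1-C_\tau\sqrt\delta$.*

*(c) Fix a small $\delta_0>0$ and let $\delta\le\delta_0$. Put $\kappa(z)=1+\delta-|z|^2$ and $\bar\kappa=r+\kappa(z_0)_+$. Assume (1.1), $\bar\kappa\to0$ and $Nr^2/\log N\to\infty$. Then for large $N$,*
$$
\mathbb E\operatorname{Av}_D|\Phi-V_{1+\delta}|\le C\delta_0\bar\kappa^2.\tag{2.2}
$$
*If also $\kappa(z_0)/r\to\infty$, then*
$$
\mathbb E\operatorname{Av}_D(1-\partial\bar\partial\Phi)\le C\delta_0^{1/4}.\tag{2.3}
$$
*The constants in (b) and (c) do not depend on $T$.*

We apply the lemmas to the disk $D(\hat z_0,\hat r)$.

*Proof of Theorem 1.4.* Combine (2.1) with Lemma 2.2(b). Since $|\mathcal E_N(f)|\le CN$, we may assume $\lambda\le CN$, and this absorbs the term $e^{-N}$. $\square$

*Proof of Theorem 1.1.* Use Lemma 2.3, with $\tau/2$ in place of $\tau$, to replace $L$ by $N\Phi$ in (2.1). Integration by parts gives
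$$
\frac{\mathcal E_N(f)}{Nr^2}=\frac1\pi\int f(x)\big[(1+\delta)\,\partial\bar\partial\Phi(\hat z_0+\hat rx)-1\big]\mathrm dA(x)+o_{\mathbb P}(1).\tag{2.4}
$$
On $\Omega$ the integral is $O(\sqrt\delta)$, by Lemma 2.4(a) and (b). Let $N\to\infty$ and then $T\to\infty$. $\square$

*Proof of Theorem 1.2(i).* By passing to subsequences, we may assume one of three cases.

If $|z_0|\le1-\tau$ for a fixed $\tau$, apply Theorem 1.1. In the other two cases, Lemma 2.2(a) lets us replace $L$ by $N\Phi$ in (2.1).

If $1-|z_0|\le Mr$ for a fixed $M$, then (2.2) bounds the expected absolute value of the resulting integral by $C_{f,M}\delta_0Nr^2$.

If $r\ll1-|z_0|\to0$, then (2.4) holds, and (2.3) bounds the expected absolute value of its integral by $C_f\delta_0^{1/4}$.

In both cases, let $N\to\infty$ and then $\delta_0\to0$. $\square$

*Proof of Theorem 1.2(ii).* Apply Lemma 2.1 with the given $T$, and let $d=\mathbb E|\xi|^2\mathbf 1(|\xi|>T)$. Then $\sigma^2\le(1-d)/(1-d/T^2)\le1-d/2$, so $\rho:=1-d/4\ge\sigma$. The number $k$ of nonzero labels satisfies
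$$
\mathbb Ek\le2N^2d/T^2=2Nrd/\log^2N .
$$
The matrix $A$ has rank at most $k+1$, and $\|A\|\le N^2$ with probability tending to one. Since $HH^*-|z|^2$ has rank at most $2k+2$, on that event we have
$$
N\Phi(z)\le N\log|z|^2+C(k+1)\log N\qquad\text{for }|z|=\rho/\sigma\ge1 .
$$
Jensen's formula on this circle and Lemma 2.2(c) give, on the same event,
$$
\mathbb E\Big[\sum_j\log_+(|\mu_j|/\rho)\,\Big|\,\text{labels}\Big]\le C(k+1)\log N .
$$
Each eigenvalue with $|\mu_j|\ge1-r$ contributes at least $d/8$. Their number is therefore
$$
O_{\mathbb P}\big(Nr/\log N+d^{-1}\log N\big)=o_{\mathbb P}(Nr).
$$
Each of them lies in $D(z_0,r)$ for a fraction at most $Cr$ of the points $z_0$ on the unit circle. If $n(z_0)$ is the number of eigenvalues in $D(z_0,r)$, the circle average of $\mathbb E\min\{1,n(z_0)/(Nr^2)\}$ thus tends to zero. Choose $z_0$ where this expectation is at most its average. $\square$

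*Proof of Corollary 1.3.* For $p=p(a)$,
$$
\min\{x^2/r,x^4/N\}\le(x^2/r)^{(4-p)/2}(x^4/N)^{(p-2)/2}=x^p .
$$
So $\mathbb E|\xi|^{p(a)}<\infty$ implies (1.1) by dominated convergence.

Now suppose $\mathbb E|\xi|^p=\infty$ and $p<p'<p(a)$. Then $\mathbb E|\xi|^2\mathbf 1(|\xi|>t)\ge t^{2-p'}$ for arbitrarily large $t$. For such $t$, choose $N$ with $T\le t\le2T$, where $T=N^{(1+a)/2}\log N$. Since $(1+a)(p'-2)/2<a$, the hypothesis of Theorem 1.2(ii) holds for these $N$. $\square$

### 2.3. Basic strategy

We reveal the rows of $Y$ one at a time and follow the conditional expectation of $|\det(\hat X-z)|^2$. When $m$ rows remain, the next row multiplies this expectation by a positive quadratic form of mean one. A deterministic inequality, (3.3) below, shows that for a typical row this form has variance of order at most $1/m$. Summing over $m$ gives logarithmic errors and proves Lemma 2.2.

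To remove the logarithms, we compare these factors at two points of $D$. Their difference is controlled by the mean value excess of the logarithm of the conditional expectation. This excess is in turn a sum of the earlier differences. The estimate therefore closes, with errors that are summable in $m$.

The closest method we know is that of Han and Song [14]. They compare the log-determinant with the logarithm of its second moment, up to an error $o(N)$, and obtain global laws for general variance profiles. The second moment is also central in [6]. Revealing a determinant row by row is classical; see [16, 21]. The function $\Phi$ is the potential of the Brown measure of a free circular perturbation, and Lemma 2.4(a) is the density bound of [5]. We include its short proof.

## 3. Proof of Lemma 2.2

In Sections 3 and 4 we use the variable $w=\sqrt Nz$. Constants may depend on the law of $\xi$ and on $T$.

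### 3.1. The averaged determinant

Let $B$ be an $N\times N$ matrix with rows $b_j$, and let $J\subset[N]$. Let $W_J$ be the Gram determinant of the rows $b_j$ with $j\notin J$, and let $\Pi_J$ be the orthogonal projection onto their common kernel. If $W_J>0$, then $\Pi_J$ has rank $|J|$. For $i\in J$ we have $W_{J\setminus i}=W_J\|b_i\|_{\Pi_J}^2$.

For $\mathbf v\in[0,\infty)^N$, write $\mathbf v^J=\prod_{j\in J}v_j$ and define
$$
Z(B,\mathbf v)=\int_0^\infty e^{-s}\det(BB^*+s\operatorname{diag}\mathbf v)\,\mathrm ds=\sum_J|J|!\,\mathbf v^JW_J .\tag{3.1}
$$
When $Z>0$, let $\mathsf P$ be the law of a pair $(J,s)$ with density $Z^{-1}e^{-s}s^{|J|}\mathbf v^JW_J$. Its expectation is $\mathsf E$. Note that $\mathsf Es=\mathsf E|J|+1$.

Pairing each $J\ni i$ with $J\setminus i$ gives
$$
Z=\|b_i\|_{\mathcal K_i}^2+v_i\operatorname{Tr}\mathcal K_i,\qquad \mathcal K_i=\sum_{J\ni i}(|J|-1)!\,\mathbf v^{J\setminus i}W_J\Pi_J .\tag{3.2}
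$$
The matrix $\mathcal K_i$ does not depend on $b_i$ or $v_i$. Put $K_i=\mathcal K_i/Z$. Then $v_iK_i=\mathsf E[\mathbf 1(i\in J)\Pi_J/|J|]$, and hence
$$
\sum_iv_i\|K_i\|\le1.\tag{3.3}
$$
If $Y'$ has independent centered entries of variance $v$, then (3.2), applied to each row, gives
$$
\mathbb EZ(B+Y',\mathbf v)=Z(B,\mathbf v+v\mathbf 1).\tag{3.4}
$$

**Lemma 3.1.** *Let $F(s)=c_0+\sum_{j=1}^m\log(s+\lambda_j)-s$, where $m\ge1$ and $\lambda_j\ge0$. Let $s_*$ be its maximizer on $[0,\infty)$, and put $x=|s-s_*|$. Then*
$$
F(s_*)-F(s)\ge c\min\{x^2/m,x\},\qquad e^{F(s_*)}\le\int_0^\infty e^F\le C\sqrt m\,e^{F(s_*)} .
$$
*Under the density proportional to $e^F$, the mean of $x^2$ is at most $6m$.*

*Proof.* Let $U=F'+1=\sum_j(s+\lambda_j)^{-1}$. By Cauchy–Schwarz, $(1/U)'\ge1/m$. Also $U(s_*)\le1$, with equality if $s_*>0$. It follows that $-(s-s_*)F'(s)\ge x^2/(m+x)$. This gives the first inequality and the upper bound on the integral. The lower bound holds because $F(s)+s$ is increasing. Finally, integration by parts gives
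$$
\int x^2e^F\le-\int(m+x)(s-s_*)F'e^F\le\int(m+2x)e^F,
$$
and $2x\le2+x^2/2$. $\square$

In particular,
$$
e^{N\Phi_v(z)}\le N^{-N}Z(A-w,v\mathbf 1)\le C\sqrt N\,e^{N\Phi_v(z)}.\tag{3.5}
$$
Together with (3.4), applied conditionally on the labels, this proves Lemma 2.2(c).

### 3.2. Revealing one row

Fix $\epsilon\in[0,1/8]$. Reveal the rows of $Y$ in an order $i_N,\dots,i_1$, and let $U_m=\{i_1,\dots,i_m\}$ be the set of rows still hidden. Let $B_m(w)$ agree with $A-w$ on the rows in $U_m$ and with $A+Y-w$ on the others. Define
$$
Z_m(w)=Z(B_m(w),\mathbf 1_{U_m}+\epsilon\mathbf 1),\qquad Q_m=Z_{m-1}/Z_m .
$$
If $Z_m=0$, set $Q_m=1$ and $K_i=0$. Let $\mathcal F_m$ be generated by all the labels, by $i_N,\dots,i_{m+1}$, and by the revealed rows. We write $\mathbb E_m$ and $\mathbb P_m$ for conditioning on $\mathcal F_m$ and $i_m$.

For $i=i_m$, abbreviate $b=b_i$, $K=K_i$, $p=\operatorname{Tr}K$ and $u=Kb^*$, all computed from $Z_m$. Let $\zeta$ be the $i$th row of $Y$. By (3.2),
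$$
1=\|b\|_K^2+(1+\epsilon)p,\qquad Q_m=\|b+\zeta\|_K^2+\epsilon p=1+2\operatorname{Re}(\zeta u)+\|\zeta\|_K^2-p.\tag{3.6}
$$
Thus $\mathbb E_mQ_m=1$, and both $\|u\|^2$ and $\|K\|_{\rm HS}^2$ are at most $\|K\|\le1$. The normalized matrix $\hat K=K/p=\mathcal K_i/\operatorname{Tr}\mathcal K_i$ does not depend on row $i$ or on its labels.

Let $\phi(x)=\min\{|x|,x^2\}$. It satisfies $\phi(x+y)\le4\phi(x)+4\phi(y)$.

**Lemma 3.2.** *(a) In the setting of Theorem 1.4,*
$$
\mathbb E_m(Q_m-1)^2\le C\|K\|,\qquad \mathbb P_m(Q_m<1/4)\le C\|K\|^2 .
$$

*(b) In the i.i.d. setting, let the order be uniformly random and independent of everything else. There are variables $e_m\ge0$ with $\mathbb Ee_m\le Cm^{-2}$ such that*
$$
\mathbb E_m\phi(Q_m-1)\le C\|K\|\log(2m)+e_m .\tag{3.7}
$$
*In particular, $\mathbb E\phi(Q_m-1)\le C\log(2m)/m$.*

*Proof.* Split $Q_m-1$ into three parts: the linear term, the off-diagonal part of the quadratic form, and $\sum_jK_{jj}(|\zeta_j|^2-1)$. The first two have conditional variance at most $C\|K\|$.

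(a) The third part also has variance at most $C\|K\|$. The first two have fourth moments at most $C\|K\|^2$, by the Marcinkiewicz–Zygmund inequality, applied twice after decoupling for the second. The third is a centered sum of independent nonnegative variables. The inequality $e^{-x}\le1-x+x^2/2$ for $x\ge0$ shows that it is below $-1/4$ with probability at most $e^{-c/\|K\|}$.

(b) Let $\varkappa_j=\mathbb E_m|\zeta_j|^4$. Estimate each summand of the third part in $L^1$ or in $L^2$, whichever is better. The conditional expectation of $\phi$ of this part is then at most
$$
C\sum_j\min\{K_{jj},\varkappa_jK_{jj}^2\}\le C\|K\|\,\Upsilon,\qquad \Upsilon=\sum_j\min\{\hat K_{jj}/\|\hat K\|,\ \varkappa_j\hat K_{jj}\}.
$$
Condition on the order and on the other rows. Then $\Upsilon$ is a sum of independent variables in $[0,1]$, and its mean is at most $\mathbb E|\zeta_{11}|^4$. Hence $\mathbb Ee^\Upsilon\le C$, and we may take $e_m=C(\Upsilon-2\log m)_+$. The last claim follows from (3.3). $\square$

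For $0<\beta\le1/2$ and $x\ge0$ we have
$$
x-1-C\log(1/\beta)\,\phi(x-1)\le\log\max\{x,\beta\}.\tag{3.8}
$$
We also have $\mathbb E_m\max\{Q_m,\beta\}\le1+\beta$.

### 3.3. Completion of the proof

Take $\epsilon=\eta^2/2$, and put
$$
h(w)=\sum_{m=1}^N\log\max\{Q_m(w),\epsilon^2\}.
$$
Then $\mathbb Ee^h\le2$.

We first compare $h$ with $L-N\Phi$. If $p\ge\epsilon$, then $Q_m\ge\epsilon^2$. If $p<\epsilon$, then by (3.6) the event $Q_m<\epsilon^2$ forces $\|\zeta\|_K\ge1/2$, which has conditional probability at most $4\epsilon$. So $h=\log(Z_0/Z_N)$ with probability at least $1-4N\epsilon$.

By (3.1), $1\le Z_N/Z(A-w,\mathbf 1)\le(1+\epsilon)^N\le2$. If $s_{\min}(\hat X-z)>\eta$, then also
$$
1\le\frac{Z_0}{|\det(A+Y-w)|^2}\le\int_0^\infty e^{-s+s\epsilon/\eta^2}\mathrm ds=2 .
$$
Let $q$ be the supremum over $D$ of $\mathbb P(s_{\min}(\hat X-z)\le\eta)$. By (3.5), for each $z\in D$ we have $|L-N\Phi-h|\le C\log N$ with probability at least $1-q-C\eta$.

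By Markov's inequality, the exceptional points have relative area at most $N^{-4}$ in $D$, with probability at least $1-CN^4(q+\eta)$. On these points we use Cauchy–Schwarz and the deterministic bound
$$
(\operatorname{Av}_D|L-N\Phi|^2)^{1/2}\le CN\log(N+\|A\|+\|Y\|).
$$
Its right side is at most $CN^2$ with probability at least $1-Ce^{-N}$. Thus
$$
\operatorname{Av}_D|L-N\Phi|\le\operatorname{Av}_D|h|+C\log N\tag{3.9}
$$
outside an event of probability $CN^4(q+\eta)+Ce^{-N}$.

For (a), use the random order and choose $\eta=N^{-B}$ so that $q+\eta\le N^{-5}$, by (1.2). Lemma 3.2(b) and (3.8) give $\mathbb Eh\ge-C\log^3N$. Since $\mathbb Eh_+\le2$, we obtain $\mathbb E|h|\le C\log^3N$, and (3.9) proves (a).

For (b), choose the order separately for each $w$, with $i_m$ minimizing $\|K_i\|$ over $U_m$. Then $\|K\|\le1/m$ by (3.3). With $\gamma=1/\log(1/\epsilon)$,
$$
\max\{x,\epsilon^2\}^{-\gamma}\le1-\gamma(x-1)+C\gamma(x-1)^2+e^2\mathbf 1(x<1/4).
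$$
Lemma 3.2(a) gives
$$
\mathbb Ee^{-\gamma h}\le\prod_{m\le N}(1+C\gamma/m+C/m^2)\le C .
$$
Hence $\mathbb Ee^{\gamma|h|}\le C$. By Jensen's inequality, $\mathbb E\exp(\gamma\operatorname{Av}_D|h|)\le C$, and (3.9) proves (b). $\square$

## 4. Proof of Lemma 2.3

Put $R=\sqrt Nr$ and $w_0=\sqrt Nz_0$. In this section $D$ denotes $D(w_0,R)$. By Lemma 2.2(a), we may assume $R\le\log^2N$. We take $\epsilon=0$ and use one uniformly random order for all $w$. Constants may also depend on $\tau$. Set
$$
m_0=\lceil R^{20}\rceil\to\infty .
$$

### 4.1. Preliminary lemmas

Write $B=B_m(w)$ and $U=U_m$, and let $P$ be the coordinate projection onto $U$. We have $Z_m(w)>0$ exactly when the revealed rows are linearly independent. This holds for all but finitely many $w$, since one of their minors is a characteristic polynomial.

In this case, put $\Gamma=(BB^*+sP)^{-1}$ and $\Lambda=B_U\Pi_U$, where $B_U$ consists of the rows in $U$. The Schur complement with respect to the revealed rows gives
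$$
\det(BB^*+sP)=W_U\det(s+\Lambda\Lambda^*),\qquad 1-B^*\Gamma B=s\,\Pi_U(s+\Lambda^*\Lambda)^{-1}.\tag{4.1}
$$
So Lemma 3.1 applies to $F(w,s)=\log\det(BB^*+sP)-s$. Denote its maximum by $F^*(w)$ and its maximizer by $s_*(w)$.

For $i\in U$, let $\mathcal R_i(s)$ be the second matrix in (4.1) with row $i$ deleted from $\Lambda$. Then $0\le\mathcal R_i\le\Pi_U$. Also
$$
\det(BB^*+sP)=\mathcal W_i(s)\big(s+\|b_i\|^2_{\mathcal R_i(s)}\big),\tag{4.2}
$$
where $\mathcal W_i$ is the principal minor omitting $i$. Put $p_i=\operatorname{Tr}K_i$ and $u_i=K_ib_i^*$. Comparing (4.2) with (3.2) gives
$$
K_i=\mathsf EK_{i,s},\qquad u_i=\mathsf Eu_{i,s},\qquad p_i=\mathsf P(i\in J)=\mathsf E[s\Gamma_{ii}].
$$
Here, by the block inversion formula,
$$
K_{i,s}=\Gamma_{ii}\mathcal R_i=\Gamma_{ii}(1-B^*\Gamma B)+u_{i,s}u_{i,s}^*,\qquad u_{i,s}=B^*\Gamma e_i .\tag{4.3}
$$

The next lemma is a variant of the distance estimate in [21]. It uses Talagrand's inequality [19]: a convex $1$-Lipschitz function of independent variables bounded by $C$ deviates from its median by $t$ with probability at most $4e^{-ct^2}$.

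**Lemma 4.1.** *Let $x$ be a row of independent copies of $\alpha+\zeta$. For deterministic $y$ and $\hat K\ge0$ with $\operatorname{Tr}\hat K=1$,*
$$
\mathbb P(\|x+y\|_{\hat K}\le1/4)\le Ce^{-c/\|\hat K\|}.
$$

*Proof.* We may assume that $\|\hat K\|$ is small. Let $I$ be the set of coordinates with label $0$. By Hoeffding's inequality, $\sum_{j\in I}\hat K_{jj}\ge1/2$ outside an event of probability $e^{-c/\|\hat K\|}$.

Condition on such labels and on the coordinates outside $I$. Then $\|x+y\|_{\hat K}$ is a convex $\|\hat K\|^{1/2}$-Lipschitz function of independent bounded variables, and its second moment is at least $1/2$. By Talagrand's inequality its median is at least $1/2$, and the claim follows. $\square$

We track two quantities:
$$
\mathcal J_m=\operatorname{Av}_D\log Z_m-\log Z_m(w_0),\qquad \theta_m=m^{-1}\mathsf E|J|\quad\text{at }w_0 .
$$
On $\Omega$, Lemma 2.4(b) gives $s_*(w)\ge\tau N/2$ at time $N$. Hence $|\partial_s^2F|\le C/N$ for $s\ge s_*$. With Lemma 3.1, this gives
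$$
\log Z_N(w)=N\log N+\tfrac12\log N+N\Phi(z)+O(1)\quad\text{on }D.\tag{4.4}
$$
Lemma 3.1 also gives $\theta_N\ge\tau/3$. By (4.4) and Lemma 2.4(a), $\mathcal J_N\le CR^2$.

Let $\mathcal A_m\in\mathcal F_m$ be the event that $\Omega$ holds and that
$$
\theta_k\ge\tau/6,\quad \mathcal J_k\le k^{1/8}\quad(m\le k\le N),\qquad Q_k(w_0)\ge k^{-1/20}\quad(m<k\le N).
$$

### 4.2. Dependence on the spectral parameter

**Lemma 4.2.** *Let $m\ge m_0$. On $\mathcal A_m$ there is an $\mathcal F_m$-measurable set $D'\subset D$ that contains $w_0$ and whose complement has relative area at most $Cm^{-1/8}$. For $w\in D'$,*
$$
\|K_i(w)\|\le Cp_i(w)/m+m^{-2}\qquad(i\in U),\tag{4.5}
$$
$$
\sum_{i\in U}\Big(\|u_i(w)-u_i(w_0)\|^2+\|K_i(w)-K_i(w_0)\|_{\rm HS}^2\Big)\le Cm^{-3/4}.\tag{4.6}
$$

*Proof.* Put $s_0=s_*(w_0)$. By Lemma 3.1 and $\theta_m\ge\tau/6$, we have $s_0\ge cm$. Let $M(w,s)=(B,\sqrt sP)$, an $N\times2N$ matrix. Let $\mathcal P(w,s)=M^*\Gamma M$ be the projection onto the range of $M^*$.

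Take $M=M(w,s_0)$ and $M_0=M(w_0,s_0)$, and let $\vartheta_j$ be the principal angles between their row spaces. Then
$$
\tfrac12\|\mathcal P(w,s_0)-\mathcal P(w_0,s_0)\|_{\rm HS}^2=\sum_j\sin^2\vartheta_j\le-\log\prod_j\cos^2\vartheta_j=\log\frac{\det MM^*\,\det M_0M_0^*}{|\det MM_0^*|^2}.
$$
The right side is Calabi's diastasis [9]. Since $\det MM_0^*$ is a polynomial in $w$, the average of $\log|\det MM_0^*|$ over $D$ is at least its value at $w_0$. Therefore
$$
\begin{aligned}
\operatorname{Av}_D\Big[F^*(w)-F(w,s_0)+\tfrac12\|\mathcal P(w,s_0)-\mathcal P(w_0,s_0)\|_{\rm HS}^2\Big]
&\le\operatorname{Av}_DF^*-F^*(w_0)\\
&\le\mathcal J_m+\log(Cm).
\end{aligned}
$$
The integrand is nonnegative. Let $D'$ be the set where $Z_m>0$ and the integrand is at most $m^{1/4}$. The area bound follows from Markov's inequality.

Fix $w\in D'$. Lemma 3.1 gives $|s_*(w)-s_0|\le C_1m^{5/8}$. So the interval $I=\{|s-s_0|\le2C_1m^{5/8}\}$ satisfies $\mathsf P(s\notin I)\le e^{-cm^{1/4}}$. We also have
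$$
\mathsf E[\Gamma_{ii}\mathbf 1(s\notin I)]\le e^{-cm^{1/4}}.\tag{4.7}
$$
Indeed, $\Gamma_{ii}\le\partial_sF+1$. This is at most one to the right of $I$. To the left of $I$ we integrate $e^F\partial_sF$ exactly, and the boundary term is exponentially small by Lemma 3.1. Since $\|K_{i,s}\|\le\Gamma_{ii}\le Cs\Gamma_{ii}/m$ on $I$, we obtain (4.5).

Let $E=0\oplus P$. Then $\partial_sM=ME/(2s)$, so
$$
\partial_s\mathcal P=\big[(1-\mathcal P)E\mathcal P+\mathcal PE(1-\mathcal P)\big]/(2s),\qquad \|\partial_s\mathcal P\|_{\rm HS}\le\sqrt m/s .
$$
Hence $\|\mathcal P(w,s)-\mathcal P(w_0,s_0)\|_{\rm HS}^2\le Cm^{1/4}$ for $s\in I$. In terms of the $N\times N$ blocks of $\mathcal P$, formula (4.3) reads
$$
u_{i,s}=s^{-1/2}\mathcal P_{12}e_i,\qquad K_{i,s}=s^{-1}\big[(\mathcal P_{22})_{ii}(1-\mathcal P_{11})+\mathcal P_{12}e_i(\mathcal P_{12}e_i)^*\big].
$$
By (4.1), $\|1-\mathcal P_{11}\|_{\rm HS}^2\le m$. Thus, for $s\in I$,
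$$
\begin{aligned}
&\sum_{i\in U}\Big(\|u_{i,s}(w)-u_{i,s_0}(w_0)\|^2+\|K_{i,s}(w)-K_{i,s_0}(w_0)\|_{\rm HS}^2\Big)\\
&\qquad\le\frac Cm\|\mathcal P(w,s)-\mathcal P(w_0,s_0)\|_{\rm HS}^2+\frac{C|s-s_0|^2}{m^2}\le Cm^{-3/4}.
\end{aligned}
$$
Now average over $s$. The region $s\notin I$ is negligible by (4.7), since $\|u_{i,s}\|^2\le\Gamma_{ii}$ and $\|K_{i,s}\|_{\rm HS}\le\sqrt m\,\Gamma_{ii}$. Applying the result at $w$ and at $w_0$ gives (4.6). $\square$

**Lemma 4.3.** *Put $\Delta_m(w)=Q_m(w)-Q_m(w_0)$. For $m>m_0$,*
$$
\mathbb E\,\mathbf 1_{\mathcal A_m}\operatorname{Av}_D\phi(\Delta_m)\le Cm^{-9/8}\log m,\tag{4.8}
$$
$$
\mathbb P\big(\mathcal A_m,\ Q_m(w_0)<2m^{-1/20}\big)+\mathbb E\,\mathbf 1_{\mathcal A_m}\operatorname{Av}_D\mathbf 1(Q_m<m^{-1/20})\le Cm^{-41/40}\log m.\tag{4.9}
$$

*Proof.* Let $i=i_m$. A subscript $0$ denotes evaluation at $w_0$. In the first three cases below, we bound $\phi(\Delta_m)$ by $4\phi(Q_m(w)-1)+4\phi(Q_m(w_0)-1)$ and use (3.7).

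*Case 1: $w\notin D'$.* By (3.3), the average of $\|K\|+\|K_0\|$ over $i$ is at most $2/m$. The area bound then gives a contribution of at most $Cm^{-9/8}\log m$.

*Case 2: $w\in D'$, and the $i$th term of (4.6) exceeds $m^{-3/2}$.* This happens for a fraction at most $Cm^{-1/4}$ of the indices. By (4.5), $\|K\|+\|K_0\|\le C/m$. The contribution is at most $Cm^{-5/4}\log m$.

In the remaining cases, $w\in D'$ and that term is at most $m^{-3/2}$. Since $K-K_0$ has rank at most $2m$, we have $|p-p_0|\le Cm^{-1/4}$.

*Case 3: $p_0\le m^{-1/8}$.* Then (4.5) gives $\|K\|+\|K_0\|\le Cm^{-9/8}$, and the contribution is at most $Cm^{-9/8}\log m$.

*Case 4: $p_0>m^{-1/8}$.* By (4.5) and the identity $K-K_0=(p-p_0)\hat K+p_0(\hat K-\hat K_0)$,
$$
\|\hat K\|_{\rm HS}^2\le C/m,\qquad \|\hat K-\hat K_0\|_{\rm HS}^2\le Cm^{-5/4}.\tag{4.10}
$$
By (3.6),
$$
\Delta_m=2\operatorname{Re}\zeta(u-u_0)+(p-p_0)(\|\zeta\|_{\hat K}^2-1)+p_0\,\zeta(\hat K-\hat K_0)\zeta^* .
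$$
The first term has conditional second moment at most $Cm^{-3/2}$. In the other two, bound $|p-p_0|$ by $Cm^{-1/4}$ and $p_0$ by one, and enlarge the event to (4.10). Given the order, this event and the matrices $\hat K,\hat K_0$ are independent of row $i$. We may therefore use the unconditional fourth moment of the entries of $\zeta$. The two second moments are at most $Cm^{-3/2}$ and $Cm^{-5/4}$. This proves (4.8).

For (4.9), consider first $w_0$. If $p_0\le m^{-1/25}$, then (4.5) and (3.7) bound the contribution by $Cm^{-26/25}\log m$. If $p_0>m^{-1/25}$, then $\|\hat K_0\|\le C/m$. Lemma 4.1 then shows that
$$
Q_m(w_0)=p_0\|b+\zeta\|^2_{\hat K_0}\ge p_0/16>2m^{-1/20}
$$
outside an event of probability $Ce^{-cm}$. For other $w$, use $\mathbf 1(|\Delta_m|>m^{-1/20})\le m^{1/10}\phi(\Delta_m)$ and (4.8). $\square$

### 4.3. The first $N-m_0$ rows

Put
$$
g_m(w)=\log\frac{Z_m(w)}{Z_N(w)}-\log\frac{Z_m(w_0)}{Z_N(w_0)} .
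$$

**Lemma 4.4.** *The event $\mathcal A_{m_0}$ has probability tending to one. On it, $\operatorname{Av}_D(g_{m_0})_+=o_{\mathbb P}(1)$, and $|g_{m_0}|\le1$ outside a set of relative area $o_{\mathbb P}(1)$.*

*Proof.* **Step 1: control of $g_m$.** Put $\ell_k(x)=\log\max\{x,k^{-1/20}\}$ and
$$
\Sigma_m(w)=\sum_{k>m}\mathbf 1_{\mathcal A_k}\big[\ell_k(Q_k(w))-\ell_k(Q_k(w_0))\big].
$$
The function $\psi(x)=\ell_k(x)-x+1$ satisfies $|\psi'(x)|\le2k^{1/20}\min\{1,|x-1|\}$. So each bracket differs from $\Delta_k$ by at most
$$
Ck^{1/20}\Big(\phi(\Delta_k)+\sqrt{\phi(\Delta_k)\,\phi(Q_k(w_0)-1)}\Big).
$$
By (4.8) and Lemma 3.2(b), the expected average of this error on $\mathcal A_k$ is at most $Ck^{-1-1/80}\log k$.

The variables $\mathbf 1_{\mathcal A_k}\Delta_k$ are martingale differences. Split them at $|\Delta_k|=1$, recenter both parts, and apply Doob's inequality to the bounded part. The expected maximal partial sum is then at most $C(\sqrt\beta+\beta)$, where $\beta=\sum_{k>m_0}\mathbb E\mathbf 1_{\mathcal A_k}\phi(\Delta_k)$. Hence
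$$
\mathbb E\operatorname{Av}_D\max_{m\ge m_0}|\Sigma_m|\to0.\tag{4.11}
$$

**Step 2: control of $\theta_m$.** Work at $w_0$, on $\mathcal A_k$. If $Q_k=0$, set $\theta_{k-1}=\theta_k$. Otherwise, let $a$ and $a'$ be the values of $\mathsf Es$ at times $k$ and $k-1$. By (4.2), the ratio of the new density of $s$ to the old one is proportional to
$$
\varrho(s)=\frac{\|b+\zeta\|^2_{\mathcal R_i(s)}}{s+\|b\|^2_{\mathcal R_i(s)}} .
$$
By (4.1), the numerator and denominator are nondecreasing, and both become nonincreasing after division by $s$. Thus $\varrho/s$ and $1/(s\varrho)$ are nonincreasing.

Chebyshev's association inequality gives $a'\le\mathsf Es^2/a$, together with the same inequality with the two times exchanged. A log-concave density on $[0,\infty)$ has second moment at most twice its squared mean, so $a\le2a'$. By Lemma 3.1, both variances are at most $6k$. Since $a\ge ck$, we conclude that $|a-a'|\le C$. Therefore
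$$
d_k:=\mathbf 1_{\mathcal A_k}(\theta_{k-1}-\theta_k)=O(1/k).
$$

For $I\subset U_k\setminus\{i\}$ we have
$$
\mathbb E_k\,|I|!\,W_I(B_{k-1})=|I|!\,W_I(B_k)+(|I|+1)!\,W_{I\cup i}(B_k).
$$
Multiply by $|I|$, sum over $I$, and average over $i$. This gives $\mathbb E[Q_k\theta_{k-1}\mid\mathcal F_k]=\theta_k$. So $\mathbb E[d_k\mid\mathcal F_k]=\mathbb E[(1-Q_k)d_k\mid\mathcal F_k]$, which has $L^1$ norm at most $Ck^{-3/2}\log k$ by Lemma 3.2(b). The centered increments have variances $O(k^{-2})$. Hence
$$
\mathbb E\max_{m\ge m_0}\Big|\sum_{k>m}d_k\Big|\to0.\tag{4.12}
$$

**Step 3: closing the estimates.** With probability tending to one, the following all hold:

- the event $\Omega$ occurs;
- the random quantity in (4.11) is at most $1$, and that in (4.12) is at most $\tau/6$;
- there is no $k>m_0$ for which $\mathcal A_k$ occurs and $Q_k(w_0)<k^{-1/20}$.

The last item follows from (4.9). Suppose these hold and $\mathcal A_{m+1}$ occurs, where $m\ge m_0$. Then $\theta_m\ge\tau/6$ and $g_m\le\Sigma_m$. Consequently
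$$
\mathcal J_m\le\mathcal J_N+1\le CR^2\le m^{1/8},
$$
so $\mathcal A_m$ occurs. Downward induction gives $\mathcal A_{m_0}$.

Finally, $g_{m_0}\le\Sigma_{m_0}$, and by (4.9) equality holds outside a set of relative area $o_{\mathbb P}(1)$. Now apply (4.11). $\square$

### 4.4. The last $m_0$ rows

The next argument follows the incompressibility method of [18].

**Lemma 4.5.** *Uniformly in $w\in D$, we have $\mathbb P(Z_0(w)<e^{-R}Z_{m_0}(w))\to0$.*

*Proof.* Let $B'$ consist of the first $n=\lceil N/2\rceil$ revealed rows of $A+Y-w$. With probability tending to one, $\|B'\|_{\rm HS}\le CN$. Put $k=m_0^8$, which is at most a power of $\log N$.

Fix $S\subset[N]$ with $|S|=k$, and fix $j\in S$. Let $\Pi$ project onto the subspace of $\mathbb C^n$ orthogonal to the columns in $S\setminus j$ and to the top $\lfloor n/2\rfloor$ left singular vectors of the column submatrix $B'_{S^c}$. It has rank at least $N/5$ and is independent of column $j$. By Lemma 4.1, $\|\Pi B'e_j\|\ge c\sqrt N$ with probability at least $1-Ce^{-cN}$. Also $\|\Pi B'_{S^c}\|\le C\sqrt N$.

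A union bound over $(S,j)$ shows that, with probability tending to one,
$$
|x_j|\le C\|x_{S^c}\|\qquad\text{for all }x\in\ker B',\ |S|=k,\ j\in S.\tag{4.13}
$$
We work on this event. Every unit vector $x\in\ker B'$ then has a set $I$ of coordinates with
$$
\|x_I\|\ge ck^{-1/4},\qquad \|x_I\|_\infty\le Ck^{-1/4}\|x_I\| .
$$
Indeed, if $\|x\|_\infty\le k^{-1/4}$, take $I=[N]$. Otherwise remove the $k$ largest coordinates and use (4.13).

Let $y$ be a row of $A+Y-w$ independent of $x$. By Chebyshev's inequality, the coordinates of $I$ with label $0$ carry at least half of $\|x_I\|^2$, except with probability $Ck^{-1/2}$. Condition on the labels and on all other coordinates. The Berry–Esseen theorem for the real or imaginary part of $yx$ gives
$$
\mathbb P(|yx|\le m_0^{-4})\le C(m_0^{-4}k^{1/4}+k^{-1/4})\le Cm_0^{-2}.
$$

For $m\le m_0$, the matrix $\hat K$ is a convex combination of projections onto unit vectors in $\ker B'$, and it is independent of $y=b+\zeta$. Markov's inequality therefore gives $\|y\|_{\hat K}^2\ge m_0^{-8}/2$ and $\|\zeta\|_{\hat K}^2\le m_0^2$, outside an event of probability $Cm_0^{-2}$. In that case
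$$
Q_m=\frac{\|y\|_{\hat K}^2}{1+\|y-\zeta\|_{\hat K}^2}\ge m_0^{-11}.
$$
So, with probability tending to one, either $Z_{m_0}=0$ or $\log(Z_0/Z_{m_0})$ equals
$$
h'=\sum_{m\le m_0}\log\max\{Q_m,m_0^{-11}\}.
$$
As in Section 3.3, Lemma 3.2(b) and (3.8) give $\mathbb E|h'|\le C\log^3m_0=o(R)$. $\square$

*Proof of Lemma 2.3.* By (4.4), on $\mathcal A_{m_0}$ there is a random constant $c_N$ such that
$$
L-N\Phi-c_N=g_{m_0}+\log(Z_0/Z_{m_0})+O(1)\quad\text{almost everywhere on }D .
$$
Let $\Theta(x)$ be the left side, evaluated at $z_0+rx$ and divided by $R^2$.

Lemma 4.4 and the bound $\mathbb E[Z_0/Z_{m_0}]\le1$ show that $\Theta_+\to0$ in $L^1$ of the unit disk. Lemmas 4.4 and 4.5 show that $\Theta\to0$ in measure. Both limits hold in probability, so we may pass to subsequences on which they hold almost surely.

By Lemma 2.4(a), $\Theta+|x|^2$ is subharmonic. By the mean value inequality, these functions are locally uniformly bounded above. Such a sequence either tends to $-\infty$ locally uniformly or has a subsequence converging in $L^1_{\rm loc}$ [15, Theorem 4.1.9]. Convergence in measure excludes the first alternative and identifies every limit. Thus $\Theta\to0$ in $L^1_{\rm loc}$, and $\int\Theta\,\Delta f\to0$. $\square$

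## 5. Proof of Lemma 2.4

Put $G=(HH^*+t)^{-1}$, $\tilde G=(H^*H+t)^{-1}$ and $g(t)=\langle G\rangle$. If $t_*>0$, then $g(t_*)=1$.

### 5.1. The density and the bulk

The maximizer lies in $[0,1]$, so $\Phi$ is continuous. For $\eta>0$, let
$$
\Phi^\eta=\max_{t>0}\big[\langle\log(HH^*+t)\rangle-t+\eta\log t\big].
$$
At the maximizer, $g+\eta/t=1$. Implicit differentiation gives
$$
\partial\bar\partial\Phi^\eta=t\langle G\tilde G\rangle+\frac{|\langle H^*G^2\rangle|^2}{\langle G^2\rangle+\eta t^{-2}} .\tag{5.1}
$$
This is nonnegative. By Cauchy–Schwarz, it is at most $t\langle G^2\rangle+\langle G^2HH^*\rangle=g\le1$. As $\eta\to0$, the functions $\Phi^\eta$ converge to $\Phi$ pointwise and locally boundedly. This proves (a).

On the open set $\{t_*>0\}$, formula (5.1) holds for $\Phi$ with $\eta=0$. Suppose that at such a point $|z|\le2$ and $\|G-1\|_2+\|A/\sqrt N\|_2\le\beta\le1$, where $t=t_*$. Then $\langle G\tilde G\rangle$ and $\langle G^2\rangle$ are $1+O(\beta)$. Since $\|H^*G\|_2^2\le g=1$, we also have
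$$
\langle H^*G^2\rangle=\langle H^*G(G-1)\rangle+\langle H^*(G-1)\rangle+\langle H^*\rangle=-\bar z+O(\beta).
$$
Therefore
$$
\partial\bar\partial\Phi\ge t_*+|z|^2-C\beta.\tag{5.2}
$$

On $\Omega$, the Hoffman–Wielandt inequality for singular values gives $\|G-(|z|^2+t)^{-1}\|_2\le C_\tau\sqrt\delta$ for $t\ge\tau/4$. For $|z|\le1-\tau$, it follows that $t_*=1-|z|^2+O(\sqrt\delta)$ and $\|G(t_*)-1\|_2=O(\sqrt\delta)$. Now (5.2) proves (b).

### 5.2. The resolvent near the edge

From now on we assume the hypotheses of (c).

**Lemma 5.1.** *For large $N$, uniformly for $z\in D$ with $\kappa=\kappa(z)>0$ and for $\delta_0r\le t\le C\bar\kappa$,*
$$
\mathbb Eg(t)=1+\kappa-t+O(\delta_0(t+\kappa)).
$$

*Proof.* We have $|z|^2=1+O(\delta_0)$ and $Nt^2/\log N\to\infty$. Put $\varphi(x)=\min\{|x|/t,x^2\}$. By (1.1) and Lemma 2.1,
$$
N\,\mathbb E\varphi(|\alpha|^2/N)=\mathbb E\min\{|\alpha|^2/t,|\alpha|^4/N\}=o(1).\tag{5.3}
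$$

Consider a principal $n\times n$ submatrix of $H$, and define $G$ for this submatrix. Let $\mathbf a$ and $\mathbf c$ be its first row and column without the diagonal entry, and let $H_1$ be the remaining block. Put $G_1=(H_1H_1^*+t)^{-1}$ and $g_1=N^{-1}\operatorname{Tr}G_1$. The Schur complement formula for the Hermitization gives
$$
G_{11}=\frac{x}{|z'|^2+txy},\qquad x=1+S,\quad y=1+\mathbf a(H_1^*H_1+t)^{-1}\mathbf a^*,
$$
where $S=\mathbf c^*G_1\mathbf c$ and $z'=z-\alpha_{11}/\sqrt N+\mathbf aH_1^*G_1\mathbf c$. Given $H_1$, the variables $x$ and $y$ are independent, each with mean $1+\delta g_1$. Also $\mathbb E[|z'-z|^2\mid H_1]\le(1+g_1)/N$.

We first bound $M_n=\mathbb EG_{11}^2$, with $M_0=0$. Note that $\mathbb Eg_1^2\le M_{n-1}$. The off-diagonal part of $S$ has second moment at most $2\delta^2\mathbb Eg_1/(Nt)$. For the diagonal part, put $X_j=|\mathbf c_j|^2(G_1)_{jj}$. Then
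$$
\varphi\Big(\sum_jX_j\Big)\le\sum_j\varphi(X_j)+\sum_{j\ne k}X_jX_k,\qquad \varphi(X_j)\le\varphi(|\mathbf c_j|^2)\big(1+(G_1)_{jj}^2\big).
$$
With (5.3), this gives
$$
\mathbb E\varphi(S)\le(4\delta^2+o(1))(1+M_{n-1}).
$$
Since $G_{11}\le1/t$, we have $G_{11}^2\le C(1+\varphi(S))+t^{-2}\mathbf 1(|z'-z|>1/2)$. Hence
$$
M_n\le C+(C\delta^2+o(1))(1+M_{n-1}).
$$
By induction, $M_n\le C$ and $\mathbb E\varphi(S)\le C\delta_0$ for all $n\le N$.

Now take $n=N$. The variable $G'=x/(|z|^2+txy)$ also has a bounded second moment, and
$$
|G_{11}-G'|\le C|z'-z|\,G'+t^{-1}\mathbf 1(|z'-z|>1/2).
$$
So $\mathbb E|G_{11}-G'|\le CN^{-1/2}+C/(Nt)=o(t)$. Write
$$
G'=\frac{x}{|z|^2}-\mathcal T,\qquad \mathcal T=\frac{x}{|z|^2}\,\frac{txy}{|z|^2+txy}.
$$
Using $x,y\ge1$, we get
$$
(1-C\delta_0)t\le\mathcal T\le(1+C\delta_0)\,t\,y\,(1+2S+\varphi(S)).
$$

Changing one row changes $g_1$ by at most $C/(Nt)$, by interlacing. The bounded differences inequality therefore gives $g_1\le C$ outside an event of probability $N^{-10}$. On that exceptional event use $\mathcal T\le2x$ and $g_1\le1/t$. Conditional independence now yields $\mathbb E\mathcal T=t(1+O(\delta_0))$.

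Interlacing also gives $|g-g_1|\le C/(Nt)=o(t)$. Hence
$$
|z|^2\,\mathbb Eg=1+\delta\,\mathbb Eg-t(1+O(\delta_0)).
$$
Since $|z|^2-\delta=1-\kappa$, the lemma follows. $\square$

### 5.3. Completion of the proof

By (3.4) and (3.5), $\mathbb Ee^{N\Phi_v}\le C\sqrt N\,e^{NV_{v+\delta}}$. Therefore
$$
\mathbb E(\Phi_v-V_{v+\delta})_+\le C\log N/N.\tag{5.4}
$$

For a matching lower bound, let $\chi(x)=\det(1-xA/\sqrt N)$. Then $\chi(0)=1$, and $\mathbb E|\chi(x)|^2\le\sum_k(\delta|x|^2)^k\le2$ for $|x|\le4$. So the average $\mathcal M$ of $\log_+|\chi|$ over $|x|=4$ has bounded expectation.

Let $\mathfrak g$ be the Green function of the disk $|x|<4$, and let $x_j$ be the zeros of $\chi$ in this disk. By Jensen's formula, the average of $|\log|\chi||$ on the boundary is at most $2\mathcal M$, and $\sum_j\mathfrak g(0,x_j)\le\mathcal M$.

The disk $D$ lies in $|z|\ge3/4$, is bounded, and has radius at least $N^{-1/2}$. Consequently
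$$
\operatorname{Av}_{z\in D}\mathfrak g(1/z,y)\le C\log N\,\mathfrak g(0,y)\qquad(|y|<4).
$$
This follows by direct integration for $|y|\le3$ and by Harnack's inequality otherwise. The Poisson–Jensen formula now gives $\operatorname{Av}_D\log|\chi(1/z)|\ge-C\mathcal M\log N$. Equivalently, after taking expectations,
$$
\mathbb E\operatorname{Av}_D\big[\langle\log HH^*\rangle-\log|z|^2\big]\ge-C\log N/N.\tag{5.5}
$$

Choosing $t=\kappa_+$ in the definition of $\Phi$ gives
$$
\Phi\ge\langle\log HH^*\rangle+\int_0^{\kappa_+}(g(t)-1)\,\mathrm dt .
$$
Use Lemma 5.1 for $t\ge\delta_0r$, and the monotonicity of $g$ for smaller $t$. The expected integral is at least $\kappa_+^2/2-C\delta_0\bar\kappa^2$. On the other hand,
$$
V_{1+\delta}-\log|z|^2=\kappa_+^2\big(1/2+O(\delta_0)\big).\tag{5.6}
$$
With (5.5), this yields $\mathbb E\operatorname{Av}_D(\Phi-V_{1+\delta})\ge-C\delta_0\bar\kappa^2$. Combining this with (5.4) proves (2.2).

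Finally, suppose $\kappa(z_0)/r\to\infty$, so that $\kappa=(1+o(1))\bar\kappa$ on $D$. We measure exceptional sets with the product of $\mathbb P$ and normalized area on $D$.

Take $v=1-\kappa$. Then $V_{v+\delta}(z)=\log|z|^2$. Testing the maximum defining $\Phi_v$ at $t_*/v$ gives
$$
\frac{\kappa\,t_*}{1-\kappa}\ge\Phi-\Phi_v\ge\big(V_{1+\delta}-\log|z|^2\big)-|\Phi-V_{1+\delta}|-(\Phi_v-V_{v+\delta})_+ .
$$
By (2.2), (5.4) and (5.6), we have $t_*\ge\kappa/4$ outside a set of measure $C\delta_0$.

Since $\langle G^2\rangle=-g'$ is decreasing in $t$, Lemma 5.1 gives
$$
\mathbb E\langle G(\kappa/4)^2\rangle\le\frac{\mathbb Eg(\kappa/8)-\mathbb Eg(\kappa/4)}{\kappa/8}\le1+C\delta_0 .
$$
Where $t_*\ge\kappa/4$, the identity $g(t_*)=1$ implies
$$
0\le\|G(t_*)-1\|_2^2=\langle G(t_*)^2\rangle-1\le\langle G(\kappa/4)^2\rangle-1 .
$$
Markov's inequality now shows that $\|G(t_*)-1\|_2\le\delta_0^{1/4}$ outside a set of measure $C\delta_0^{1/2}$. Off this set and on $\Omega$, (5.2) gives $\partial\bar\partial\Phi\ge1-C\delta_0^{1/4}$. Together with part (a), this proves (2.3). $\square$

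## References

1. A. Aggarwal, Bulk universality for generalized Wigner matrices with few moments, *Probab. Theory Related Fields* 173 (2019).
2. J. Alt, L. Erdős, T. Krüger, Local inhomogeneous circular law, *Ann. Appl. Probab.* 28 (2018).
3. J. Alt, L. Erdős, T. Krüger, Spectral radius of random matrices with independent entries, *Probab. Math. Phys.* 2 (2021).
4. Z. D. Bai, Circular law, *Ann. Probab.* 25 (1997).
5. S. Belinschi, Z. Yin, P. Zhong, The Brown measure of a sum of two free random variables, one of which is triangular elliptic, arXiv:2209.11823.
6. C. Bordenave, D. Chafaï, D. García-Zelada, Convergence of the spectral radius of a random matrix through its characteristic polynomial, *Probab. Theory Related Fields* 182 (2022).
7. P. Bourgade, H.-T. Yau, J. Yin, Local circular law for random matrices, *Probab. Theory Related Fields* 159 (2014).
8. P. Bourgade, H.-T. Yau, J. Yin, The local circular law II: the edge case, *Probab. Theory Related Fields* 159 (2014).
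9. E. Calabi, Isometric imbedding of complex manifolds, *Ann. of Math.* 58 (1953).
10. G. Cipolloni, L. Erdős, D. Schröder, Mesoscopic central limit theorem for non-Hermitian random matrices, *Probab. Theory Related Fields* 188 (2024).
11. J. Ginibre, Statistical ensembles of complex, quaternion, and real matrices, *J. Math. Phys.* 6 (1965).
12. V. L. Girko, Circular law, *Theory Probab. Appl.* 29 (1985).
13. F. Götze, A. Naumov, A. Tikhomirov, On local laws for non-Hermitian random matrices and their products, arXiv:1708.06950.
14. Y. Han, Z. Song, A new second-moment method for spectral measures of inhomogeneous non-Hermitian random matrices, arXiv:2611.25547.
15. L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer.
16. H. H. Nguyen, V. Vu, Random matrices: law of the determinant, *Ann. Probab.* 42 (2014).
17. M. Osman, Bulk universality for sparse complex non-Hermitian random matrices, arXiv:2508.03631.
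18. M. Rudelson, R. Vershynin, The Littlewood–Offord problem and invertibility of random matrices, *Adv. Math.* 218 (2008).
19. M. Talagrand, A new look at independence, *Ann. Probab.* 24 (1996).
20. T. Tao, V. Vu, Random matrices: the circular law, *Commun. Contemp. Math.* 10 (2008).
21. T. Tao, V. Vu, with an appendix by M. Krishnapur, Random matrices: universality of ESDs and the circular law, *Ann. Probab.* 38 (2010).
22. T. Tao, V. Vu, Random matrices: universality of local spectral statistics of non-Hermitian matrices, *Ann. Probab.* 43 (2015).
23. J. Yin, The local circular law III: general case, arXiv:1212.6599.
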